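\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}{Algorithm}

\newcommand{\C}{\mathcal C}
\newcommand{\Q}{\mathcal Q}
\newcommand{\e}{\mathrm e}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\vbl}{\operatorname{vbl}}
\newcommand{\Bad}{\operatorname{Bad}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Ins}{\mathsf{Insert}}
\newcommand{\Drop}{\mathsf{Drop}}
\newcommand{\Rev}{\mathsf{Reveal}}
\newcommand{\Rel}{\mathsf{Release}}
\newcommand{\Prop}{\mathsf{Propose}}
\newcommand{\NP}{\mathbf{NP}}
\newcommand{\RP}{\mathbf{RP}}

\title{A Counting and Sampling Lov\'asz Local Lemma\\ Beyond the Quadratic Barrier}
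\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give efficient algorithms that approximately count and exactly sample the solutions of a general constraint satisfaction problem whenever
\[
pD\Delta\log D\lesssim 1 .
\]
Here $p$ is the violation probability, $D$ is the dependency degree, and $\Delta$ is the largest number of constraints containing one variable. For bounded $\Delta$ this is the existence threshold of the Lov\'asz Local Lemma up to a logarithm, whereas earlier algorithms need $pD^2\lesssim1$. For $k$-SAT our algorithms work up to $\Delta=2^{k/2}/12$. Hardness is known from $5\cdot2^{k/2}$, so this determines the counting threshold of bounded-degree $k$-SAT up to an absolute constant.

The algorithms come from one \emph{signed resampling expansion}. It also applies to permutations, where it counts and samples Latin transversals within a constant factor of their existence threshold. In contrast, we show that the quantum local lemma has no counting version for any $p$, unless $\NP=\RP$.
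\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider a constraint satisfaction problem (CSP) in which a random assignment violates each constraint with probability at most $p$, and each constraint shares variables with at most $D$ others. The Lov\'asz Local Lemma (LLL)~\cite{EL75} provides a solution if $\e p(D+1)\le1$. This is asymptotically optimal~\cite{She85}, and the Moser--Tardos algorithm~\cite{MT10} finds a solution under the same hypothesis.

Counting and sampling solutions have needed stronger hypotheses. Work starting with Moitra~\cite{Moi19} and Guo, Jerrum, and Liu~\cite{GJL19} reached $pD^5\lesssim1$ for general CSPs, up to factors depending on width and domain size~\cite{HWY22}, and exponents close to $2$ for atomic constraints on large domains~\cite{WY24}. Liu, Wang, Yin, Zhang, and Zhou~\cite{LWYZZ26} then obtained approximate counting and exact sampling for all CSPs with
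\begin{equation}\label{eq:quadratic}
4\e p(D+1)^2\le1 .
\end{equation}

As a condition on $p$ and $D$ alone, \eqref{eq:quadratic} is optimal up to a constant unless $\NP=\RP$~\cite{BGGGS19}. The hard instances, however, are special: each variable lies in about $D/2$ constraints. They leave open what happens when the dependencies of a constraint are spread over many variables. Two basic cases illustrate the gap. If every variable lies in two constraints, as when we label the edges of a graph subject to conditions at its vertices, then \eqref{eq:quadratic} is a factor of order $D$ away from the existence threshold. For $k$-SAT, \eqref{eq:quadratic} allows each variable to occur $O(2^{k/2}/k)$ times, while hardness is known only from $5\cdot2^{k/2}$ occurrences~\cite{BGGGS19}. This leads to the following question.
\begin{center}
\emph{What makes counting harder than finding a solution, and when do the two thresholds meet?}
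\end{center}

\subsection{Our Results}

We show that the second factor $D$ in \eqref{eq:quadratic} can be replaced, up to a logarithm, by the number of constraints per variable.

Let $\Phi=(V,\Q,\C)$ be a CSP with $n$ variables, $m$ constraints and $Z_\Phi$ solutions. Besides $p$ and $D$ we use
\begin{itemize}
\item the \emph{domain size} $q$, the largest number of values of a variable;
\item the \emph{width} $k$, the largest number of variables in a constraint;
\item the \emph{variable degree} $\Delta$, the largest number of constraints containing a variable.
\end{itemize}
We assume $D\ge1$, so that $2\le\Delta\le D+1$. Our algorithms work under either of two conditions.

\begin{condition}[General CSPs]\label{cond:general}
The constraints are arbitrary, and
\[
256\,pD\Delta\lceil\log_2(D+1)\rceil\le1 .
\]
\end{condition}

\begin{condition}[$k$-SAT]\label{cond:sat}
$\Phi$ is a CNF formula with exactly $k$ distinct variables in every clause, and
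\[
\Delta\le 2^{k/2}/12 .
\]
\end{condition}

General constraints are given by truth tables or by an evaluation oracle. Put $\Lambda=Dq^k$ under Condition~\ref{cond:general}, and $\Lambda=k\Delta$ under Condition~\ref{cond:sat}.

\begin{theorem}[Deterministic approximate counting]\label{thm:det}
Given $\Phi$ satisfying Condition~\ref{cond:general} or~\ref{cond:sat} and $0<\eps<1$, a deterministic algorithm computes a number in $[(1-\eps)Z_\Phi,(1+\eps)Z_\Phi]$. For fixed $k,q,D$, its running time is polynomial in $n$ and $1/\eps$.
\end{theorem}

\begin{theorem}[Randomized approximate counting]\label{thm:rand}
On the same inputs, a randomized algorithm computes such a number with probability at least $3/4$, in expected time $\widetilde O(n+\poly(\Lambda)\,m^2/\eps^2)$.
\end{theorem}

\begin{theorem}[Near-linear time exact sampling]\label{thm:sample}
Given $\Phi$ satisfying Condition~\ref{cond:general} or~\ref{cond:sat}, a randomized algorithm outputs an exactly uniform solution in expected time $\widetilde O(n+\poly(\Lambda)\,m)$.
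\end{theorem}

Unsatisfiable instances with $pD=O(1)$ exist already for $\Delta=2$, because Shearer's bound is tight in the variable model on trees~\cite{HLLWX17}. For bounded $\Delta$, Condition~\ref{cond:general} is therefore within a factor $O(\log D)$ of the \emph{existence} threshold. It assumes nothing about the predicates, the domains, or the number of variables that two constraints share. Condition~\ref{cond:sat} is within a factor $60$ of the hardness bound of~\cite{BGGGS19}. The order $2^{k/2}$ had been reached for monotone formulas by Hermon, Sly, and Zhang~\cite{HSZ19}.

Liu et al.~\cite[Section~7]{LWYZZ26} ask whether expansions of this kind exist beyond independent variables. For permutations, the original setting of the lopsided LLL, they do. Identify a permutation $x$ of $[n]$ with its set of cells $\{(v,x(v))\}\subseteq[n]^2$.

\begin{theorem}[Permutations]\label{thm:perm}
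Given a graph on $[n]^2$ of maximum degree at most $n/128$, consider the permutations whose cells form an independent set. Their number has an FPRAS, and an exactly uniform one can be sampled in expected polynomial time.
\end{theorem}

This covers the Latin transversals of an $n\times n$ array in which each symbol occurs at most $n/128$ times. Erd\H os and Spencer~\cite{ES91} proved existence for up to $(n-1)/16$ occurrences, and existence can fail at $n$. It also covers packings of two $n$-vertex graphs whose maximum degrees have product at most $n/128$; compare~\cite{SS78}.

For quantum constraints the answer is negative. The quantum LLL~\cite{AKS12} says that local projectors of relative rank at most $p$ have a nonzero common kernel when $\e p(D+1)\le1$.

\begin{theorem}[No quantum counting LLL]\label{thm:quantum}
Fix any $q\ge2$. Consider projectors acting on pairs of $q$-dimensional qudits, each of relative rank at most $1/q$, with every qudit in at most three projectors. Unless $\NP=\RP$, the dimension of their common kernel has no FPRAS.
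\end{theorem}

Here $D\le4$, while $p\le1/q$ is as small as we please.

These results do not settle the threshold for every pair $(D,\Delta)$. Condition~\ref{cond:general} improves on \eqref{eq:quadratic} only when $\Delta\log D\ll D$, and we have no matching hardness result for intermediate $\Delta$. Also, for general constraints our running times contain a power of $q^k$, which the randomized algorithms of~\cite{LWYZZ26} avoid.

\subsection{Technical Overview}

As in~\cite{WY24,LWYZZ26}, we add the constraints one at a time. The task is to compare the uniform solutions of $\C\setminus\{c\}$ with those of $\C$.

\subsubsection{A Signed Resampling Expansion}
To repair a violation of $c$, we would like to resample its variables. This has a predictable effect only if no enforced constraint reads those variables, so we first stop enforcing the constraints that do. There are two exact ways to dispose of a constraint $b$. We can \emph{reveal} its variables, which involves up to $D$ further constraints. Or we can \emph{drop} it, writing $\mathbf 1_b=1-\mathbf 1_{\neg b}$, which creates a negative term in which $b$ is violated. When nothing reads the assigned variables, we resample them and put the constraints back.

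\subsubsection{Light and Heavy Constraints}
The $2$-tree expansion of~\cite{LWYZZ26} in effect reveals every neighbor of a violated constraint and drops the constraints at distance two. Its cost is $pD^2$. We reveal only those neighbors whose conditional violation probability has become large, and drop the others at once. An event of probability $p$ carries $\log(1/p)$ bits of information, and each variable is seen by only $\Delta$ constraints. One therefore expects only about $\Delta\log(1/p)$ heavy neighbors, each costing $pD$. Finner's inequality turns this into a potential function.

For $k$-SAT, a clause is heavy only when about half of its variables are assigned, so a violation accounts for $O(\Delta)$ heavy clauses. Each is satisfied after about two revealed variables. The total cost is $O(p\Delta^2)$.

\subsubsection{Counting and Sampling}
The expansion expresses the ratio of two consecutive partition functions as an absolutely convergent sum over sequences of moves. We count by truncating this sum or by sampling its terms. To sample a solution, we carry one assignment through the expansion, forwards along positive terms and backwards along negative ones. This is an absorbing process that makes a constant expected number of moves per constraint.

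\subsection{Related Work}

\subsubsection{Counting and Sampling}
Achlioptas~\cite{Ach26} and Jain, Mizgerd, and Pham~\cite{JMP26} proved asymmetric versions of \eqref{eq:quadratic}. Their criteria involve all constraints within distance two, so they remain quadratic on locally tree-like instances. Both papers realize inclusion--exclusion as a flow, and our occupation argument in Section~\ref{sec:sample} follows the absorption lemma of~\cite{Ach26}. Following a path through cancelling terms goes back to the involution principle of Garsia and Milne~\cite{GM81}. Classifying constraints by their conditional violation probability is an idea of Beck~\cite{Bec91}.

\subsubsection{Other Probability Spaces}
Resampling a permutation by random transpositions is due to Harris and Srinivasan~\cite{HS17}, and is an instance of the resampling oracles of~\cite{HV20}. Those algorithms find a solution, but not a uniform one. Mann and Waite~\cite{MW25} gave counting algorithms for commuting projectors in a local lemma regime, and for general projectors under additional hypotheses. Theorem~\ref{thm:quantum} shows that some additional hypothesis is necessary.

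\section{Preliminaries and Notation}

\subsection{Constraint Satisfaction Problems}
Let $\nu$ be the uniform measure on the product space $\Q$. Write $\vbl(b)$ for the nonempty set of variables of $b$, and $\Q_W$ for the assignments to $W\subseteq V$. For $A\subseteq\C$, let $\nu(A)$ be the probability that all of $A$ is satisfied, and let $\mu_A$ be $\nu$ conditioned on this event. We abbreviate $A\cup\{b\}$ and $A\setminus\{b\}$ to $A+b$ and $A-b$.

A partial assignment $\sigma$ assigns $|\sigma|$ variables, and $\sigma\alpha$ is its extension by $\alpha$. It \emph{touches} $b$ if it assigns a variable of $b$. Put
\[
p_b^\sigma=\nu(\neg b\mid\sigma),\qquad p_b=\nu(\neg b).
\]
Let $\Bad(b,\sigma)$ be the set of assignments $\alpha$ to the unassigned variables of $b$ for which $\sigma\alpha$ violates $b$.

Fix orders on variables and constraints, and let $\C_i$ consist of the first $i$ constraints. For a satisfiable instance,
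\begin{equation}\label{eq:telescope}
Z_\Phi=|\Q|\prod_{i=1}^m\rho_i^{-1},\qquad \rho_i=\frac{\nu(\C_{i-1})}{\nu(\C_i)}\ge1 .
\end{equation}
The parameters of $\Phi$ are upper bounds for those of each $\C_i$. Our proofs use them only as upper bounds, so they apply to each $\C_i$.

\subsection{Finner's Inequality}
\begin{theorem}[\cite{Fin92}]\label{thm:finner}
Let $f_1,\dots,f_r$ be nonnegative functions of independent random variables, such that each variable affects at most $\Delta$ of the functions. Then $\E\prod_i f_i^{1/\Delta}\le\prod_i(\E f_i)^{1/\Delta}$.
\end{theorem}

\subsection{Computational Model}
We count constraint evaluations, data accesses, arithmetic operations including $\exp$ and $\log$, and random choices among computed probabilities. These probabilities can be evaluated to any precision, so the choices can be made exactly from unbiased bits. The notation $\widetilde O$ hides logarithmic factors.

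\section{Signed Resampling Expansion}\label{sec:expansion}

\subsection{States and Moves}
A \emph{state} is a pair $u=(A,\sigma)$, where $A\subseteq\C$ is the set of \emph{active} constraints and $\sigma$ is a partial assignment. It carries the measure
\[
\pi_u(x)=\nu(x\mid\sigma)\,\mathbf 1[x\text{ satisfies }A],
\]
of total mass $|\pi_u|\le1$. The \emph{final} state is $u_*=(\C,\varnothing)$. Let $T(u)$ be the set of active constraints touched by $\sigma$.

\begin{definition}[Move]\label{def:move}
A \emph{move} at $u$ consists of a finite, possibly empty, list of states $u_i$, called its \emph{children}, nonzero real \emph{coefficients} $w_i$, and a coupling of the two measures
\begin{equation}\label{eq:sides}
\pi_u\oplus\bigoplus_{w_i<0}|w_i|\,\pi_{u_i}
\qquad\text{and}\qquad
\bigoplus_{w_i>0}w_i\,\pi_{u_i}.
\end{equation}
Each summand lives on its own copy of the space of assignments.
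\end{definition}

A coupling is a measure on pairs with the two given marginals. To \emph{follow} it from a point on either side is to sample the other coordinate conditionally. Comparing masses in \eqref{eq:sides} gives
\begin{equation}\label{eq:mass}
|\pi_u|=\sum_i w_i\,|\pi_{u_i}| .
\end{equation}

We use four moves. The first three are pointwise identities:
\begin{align*}
\Ins(b),\ b\notin A:&& \pi_{A,\varnothing}&=\pi_{A+b,\varnothing}+\sum_{\alpha\in\Bad(b,\varnothing)}\nu(\alpha)\,\pi_{A,\alpha},\\
\Drop(b),\ b\in A:&& \pi_{A,\sigma}&=\pi_{A-b,\sigma}-\sum_{\alpha\in\Bad(b,\sigma)}\nu(\alpha\mid\sigma)\,\pi_{A-b,\sigma\alpha},\\
\Rev(b,W),\ b\in A:&& \pi_{A,\sigma}&=\sum_{\alpha\in\Q_W:\ p_b^{\sigma\alpha}<1}\nu(\alpha\mid\sigma)\,\pi_{A,\sigma\alpha}.
\end{align*}
In the last line, $W$ is a set of unassigned variables of $b$. In all three cases, each assignment $x$ is in the support of at most one summand on each side of \eqref{eq:sides}. The coupling keeps $x$ and only changes the copy.

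The fourth move, $\Rel$, is available when $\sigma\ne\varnothing$ and $T(u)=\varnothing$. Its only child is $(A,\sigma')$, with coefficient $1$, where $\sigma'$ forgets the first $\min\{k,|\sigma|\}$ variables of $\sigma$. In the forward direction the coupling redraws these variables uniformly. In the backward direction it overwrites them with their values in $\sigma$. This is a coupling because no active constraint reads them.

A \emph{strategy} chooses a move at every state other than $u_*$. At $(A,\varnothing)$ we always insert the first inactive constraint. Our two main strategies classify the constraints of $T(u)$ as \emph{light} or \emph{heavy}. When $\sigma\neq\varnothing$, they apply the first available rule:
\begin{enumerate}
\item drop the first light constraint of $T(u)$;
\item reveal variables of the first heavy constraint of $T(u)$;
\item release.
\end{enumerate}

\subsection{Convergence of the Expansion}

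\begin{definition}[Potential]\label{def:potential}
Let $0<\beta\le1/256$. A \emph{$\beta$-potential} for a strategy is a function $H\ge1$ on states such that $H(A,\varnothing)=\e^{4\beta|\C\setminus A|}$ and the move chosen at every $u\ne u_*$ satisfies
\begin{equation}\label{eq:drift}
\sum_i|w_i|\,H(u_i)\le\e^{-\beta}H(u).
\end{equation}
\end{definition}

For later use we note that, in this range of $\beta$,
\begin{equation}\label{eq:insert}
\e^{-4\beta}+2.5\beta\le\e^{-\beta}.
\end{equation}

A \emph{history} from $u$ is a finite sequence of successive choices of a child, starting at $u$. Its weight $w(h)$ is the product of the chosen coefficients. We write $H(h)$ and $\pi_h$ for the potential and measure of its last state. The history is \emph{complete} if that state is $u_*$, and \emph{positive} or \emph{negative} according to the sign of $w(h)$.

Fix $c\in\C$ and let $u_0=(\C-c,\varnothing)$. The move at $u_0$ is $\Ins(c)$. Its first child gives a complete history $h_0$ of weight $1$. The other nonempty histories from $u_0$ are called \emph{nontrivial}. Let $M_t$ be the sum of $|w(h)|H(h)$ over nontrivial histories of length $t$.

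\begin{lemma}[Convergence]\label{lem:convergence}
Suppose the strategy has a $\beta$-potential.
\begin{enumerate}
\item For every state $u$, with sums taken over the complete histories from $u$,
\[
\sum_h|w(h)|\le H(u),\qquad |\pi_u|=\nu(\C)\sum_h w(h).
\]
In particular, $\nu(\C)>0$ and $|\pi_u|\le\nu(\C)H(u)$.
\item We have $M_t\le4\beta\,\e^{-\beta(t-1)}$ and $\sum_{t\ge1}M_t\le4$. The nontrivial complete histories of length at least $t$ have total absolute weight at most $M_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S_t$ consist of the histories from $u$ of length $t$, together with the shorter complete ones. Induction on $t$, using \eqref{eq:drift} and \eqref{eq:mass}, gives
\[
\sum_{h\in S_t}|w(h)|H(h)\le H(u),\qquad \sum_{h\in S_t}w(h)|\pi_h|=|\pi_u|.
\]
Since $H(u_*)=1$, the first relation bounds the total absolute weight of complete histories. By \eqref{eq:drift} and $|\pi_h|\le1\le H(h)$, the histories of length exactly $t$ contribute at most $\e^{-\beta t}H(u)$ to the second sum in absolute value. Letting $t\to\infty$ proves the identity in (1). Taking $u=(\varnothing,\varnothing)$ shows $\nu(\C)>0$.

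For (2), inequality \eqref{eq:drift} at $u_0$ gives $M_1\le\e^{3\beta}-1\le4\beta$. At the other states it gives $M_{t+1}\le\e^{-\beta}M_t$. Hence
\[
\sum_tM_t\le\frac{\e^{3\beta}-1}{1-\e^{-\beta}}=\e^\beta+\e^{2\beta}+\e^{3\beta}\le4 .
\]
The last assertion follows by applying (1) at the end of each nontrivial history of length $t$.
\end{proof}

In particular,
\begin{equation}\label{eq:ratio}
\rho:=\frac{\nu(\C-c)}{\nu(\C)}=1+\sum_{h\text{ nontrivial, complete}}w(h).
\end{equation}

\subsection{A Potential for General Constraints}

\begin{lemma}\label{lem:general}
Assume Condition~\ref{cond:general}, and let $L=\lceil\log_2(D+1)\rceil$. There is a strategy with a $\beta$-potential for $\beta=1/(256D\Delta L)$.
\end{lemma}

\begin{proof}
Set
\[
\delta=\frac1{11L},\qquad\gamma=\frac\delta\Delta,\qquad\tau=\frac\gamma4 .
\]
Each of $D,\Delta,L$ is at most $2^L$, so $1/\beta\le2^{11L}$. We therefore have
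\begin{equation}\label{eq:constants}
p\le\beta,\qquad\beta^{-\delta}\le2,\qquad\gamma\ln2\ge16\beta D,\qquad\e^{14\beta D}\le1.1 .
\end{equation}
It follows that $s^{1-\delta}\le2\max\{s,\beta\}$ for all $s\in[0,1]$.

Call $b\in T(u)$ light if $p_b^\sigma\le\tau$. For a heavy constraint, reveal all its unassigned variables. Define
\[
H(A,\sigma)=\exp\Bigl(4\beta|\C\setminus A|+\beta\lceil|\sigma|/k\rceil\Bigr)
\prod_{a\in T(A,\sigma)}\e^{13\beta}\left(\frac{\tau+p_a^\sigma}{\tau+p_a}\right)^{\gamma}.
\]
Since $(1+p_a/\tau)^\gamma\le\e^{4\beta}$, every factor is at least $1$.

We first bound the effect of assigning the variables of an inactive constraint. Let $b\notin A$, let $W$ be its set of unassigned variables, and let $E\subseteq\Q_W$. We claim that
\begin{equation}\label{eq:key}
\sum_{\alpha\in E}\nu(\alpha)H(A,\sigma\alpha)\le\e^{14\beta D}\,\nu(E)^{1-\delta}\,H(A,\sigma).
\end{equation}
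For $a\in A$, put $f_a(\alpha)=(\tau+p_a^{\sigma\alpha})/(\tau+p_a^\sigma)$. This function has mean $1$ and depends only on $W\cap\vbl(a)$. Assigning $W$ touches at most $D$ new active constraints, each of which had $p_a^\sigma=p_a$. It raises $\lceil|\sigma|/k\rceil$ by at most one. Thus
\[
H(A,\sigma\alpha)\le\e^{14\beta D}H(A,\sigma)\prod_{a\in A}f_a(\alpha)^\gamma .
\]
H\"older's inequality and Theorem~\ref{thm:finner} give
\[
\E\Bigl[\mathbf 1_E\prod_af_a^{\delta/\Delta}\Bigr]\le\nu(E)^{1-\delta}\Bigl(\E\prod_af_a^{1/\Delta}\Bigr)^{\delta}\le\nu(E)^{1-\delta},
\]
which proves \eqref{eq:key}. We also record that, for $b\in T(A,\sigma)$,
\begin{equation}\label{eq:factor}
\frac{H(A,\sigma)}{H(A-b,\sigma)}=\e^{9\beta}\left(\frac{\tau+p_b^\sigma}{\tau+p_b}\right)^\gamma .
\end{equation}
It remains to bound $R=\sum_i|w_i|H(u_i)/H(u)$ for each move.

\emph{Insert.} By \eqref{eq:key}, \eqref{eq:constants} and \eqref{eq:insert}, we have $R\le\e^{-4\beta}+2.2\beta\le\e^{-\beta}$.

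\emph{Drop.} Let $s=p_b^\sigma\le\tau$. Then $1+s/\tau\ge2^{s/\tau}$, so \eqref{eq:factor} is at least $\e^{5\beta}2^{4s}\ge\e^{5\beta+2.7s}$. Applying \eqref{eq:key} to $A-b$ gives
\[
R\le\e^{-5\beta-2.7s}\bigl(1+2.2(s+\beta)\bigr)\le\e^{-\beta}.
\]

\emph{Reveal.} Before the move $p_b^\sigma>\tau$, and in every child $p_b^{\sigma\alpha}=0$. The quantity \eqref{eq:factor} therefore falls by a factor of at least $2^\gamma$. Applying \eqref{eq:key} to $A-b$ gives $R\le2^{-\gamma}\e^{14\beta D}\le\e^{-\beta}$.

\emph{Release.} The set $T$ stays empty and $\lceil|\sigma|/k\rceil$ falls by one, so $R=\e^{-\beta}$.
\end{proof}

\subsection{A Potential for \texorpdfstring{$k$}{k}-SAT}

\begin{lemma}\label{lem:sat}
Under Condition~\ref{cond:sat}, there is a strategy with a $\beta$-potential for $\beta=2^{-k}$.
\end{lemma}

\begin{proof}
Since $\Delta\ge2$, we have $k\ge10$. Put $s=2^{-k/2}$ and $J=\lfloor k/2\rfloor-1$. Then
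\[
\beta=s^2,\qquad s\le\tfrac1{32},\qquad s\Delta\le\tfrac1{12},\qquad 5sJ\le1,\qquad k/J\le\tfrac{11}4 .
\]
Let $j_b$ be the number of assigned variables of a touched clause $b$. Call $b$ light if $\sigma$ satisfies it or if $j_b\le J$. For a heavy clause, reveal just its first unassigned variable. If it has none, take $W=\varnothing$; the clause is then violated and the move has no children.

Set $\psi_b=0$ if $\sigma$ satisfies $b$, and $\psi_b=2s\min\{1,(j_b-1)/J\}$ otherwise. Define
\[
\ln H(A,\sigma)=4\beta|\C\setminus A|+\beta\lceil|\sigma|/k\rceil+\sum_{b\in T(A,\sigma)}(10\beta+\psi_b).
\]
Assigning one variable raises the last sum by at most
\[
\Delta\max\{10\beta,\,2s/J\}=2s\Delta/J\le1/(6J).
\]
Hence assigning up to $k$ variables multiplies $H$ by at most $\e^{11/24+\beta}<2$. Let $R$ be as in the preceding proof.

\emph{Insert.} By \eqref{eq:insert}, $R\le\e^{-4\beta}+2\beta\le\e^{-\beta}$.

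\emph{Drop.} If $b$ is satisfied, then $R=\e^{-6\beta}$. Otherwise $p_b^\sigma=2^j\beta$ with $1\le j=j_b\le J$, and
\[
R\le\e^{-6\beta-\psi_b}\,(1+2^{j+1}\beta).
\]
The inequality $2^{j+1}\beta\le4\beta+2s(j-1)/J$ holds at $j=1$ and at $j=J+1$. By convexity it holds in between, so $R\le\e^{-2\beta}$.

\emph{Reveal.} This move is used only when all touched active clauses are heavy. They all have the maximum value $\psi=2s$, so their terms cannot increase. Each of the at most $\Delta$ newly touched clauses contributes exactly $10\beta$. One of the two values of the revealed variable satisfies $b$ and lowers $\psi_b$ to zero. Since $(1+\e^{-2s})/2=\e^{-s}\cosh s\le\e^{-s+\beta/2}$, we obtain
\[
R\le\exp\bigl(10\beta\Delta+\beta-s+\beta/2\bigr)\le\exp\bigl(-s/6+3\beta/2\bigr)\le\e^{-\beta}.
\]

\emph{Release.} As before, $R=\e^{-\beta}$.
\end{proof}

\subsection{Implementation}\label{sec:implementation}
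A move changes at most $k$ entries of $\sigma$ and the status of at most one constraint. We store a history as a stack of these changes. We keep the assigned variables and the inactive, light, and heavy constraints in search trees. A move has at most $q^k+1$ children, and each ratio $H(u_i)/H(u)$ involves at most $k\Delta+1$ constraints. Their conditional probabilities can be computed by enumeration. For clauses there are at most two children and no enumeration is needed. Thus listing the children and their potential ratios, following the coupling, and undoing a move each take time $\widetilde O(\poly(\Lambda))$.

\section{Deterministic Approximate Counting}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Use the strategy of Lemma~\ref{lem:general} or~\ref{lem:sat}. For each $i$, apply \eqref{eq:ratio} to $\C_i$ and its last constraint, and keep only the histories of length at most $t=\lceil\beta^{-1}\ln(4m/\eps)\rceil$. By Lemma~\ref{lem:convergence}(2), the resulting sum $\widehat\rho_i$ satisfies
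\[
|\widehat\rho_i-\rho_i|\le4\beta\e^{-\beta t}\le\frac\eps{4m}\le\frac\eps{4m}\,\rho_i .
\]
Substituting these values in \eqref{eq:telescope} gives relative error at most $\eps$. We enumerate at most $(t+1)(q^k+1)^t$ histories for each $i$, and their weights are products of at most $t$ rational coefficients. For fixed $k,q,D$ we have $t=O(\log(4m/\eps))$ and $m\le n(D+1)$, so the total time is polynomial.
\end{proof}

\section{Randomized Approximate Counting}\label{sec:rand}

The potential lets us generate each term of \eqref{eq:ratio} with probability equal to its absolute value.

\begin{algo}[$\Prop$]\leavevmode
\begin{enumerate}
\item Choose a child $u_i\neq u_*$ of $u_0$ with probability $|w_i|H(u_i)$. With the remaining probability, return $\bot$.
\item While the current state $u$ is not $u_*$, choose a child $u_i$ with probability $|w_i|H(u_i)/H(u)$. With the remaining probability, return $\bot$.
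\item Return the history of choices.
\end{enumerate}
\end{algo}

\begin{lemma}\label{lem:propose}
$\Prop$ returns each nontrivial complete history $h$ with probability $|w(h)|$. It makes at most five choices in expectation.
\end{lemma}

\begin{proof}
The probabilities in each step sum to at most one, by $M_1\le4\beta$ and \eqref{eq:drift}. They telescope along a history, so a nontrivial $h$ is visited with probability $|w(h)|H(h)$. For complete $h$ this equals $|w(h)|$. The expected number of choices is at most $1+\sum_tM_t\le5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rand}]
Let $Y=1$ if $\Prop$ returns $\bot$, and $Y=1+\operatorname{sgn}w(h)$ if it returns $h$. By \eqref{eq:ratio} and Lemmas~\ref{lem:convergence} and~\ref{lem:propose},
\[
\E Y=\rho,\qquad\operatorname{Var}Y\le\E(Y-1)^2\le4\beta .
\]
For each $\rho_i$, average $N=\lceil128\beta m/\eps^2\rceil$ independent copies of this estimator, and let $P$ be the product of the $m$ averages. Then $\E P=\prod_i\rho_i$, and
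\[
\frac{\operatorname{Var}P}{(\E P)^2}\le\Bigl(1+\frac{4\beta}N\Bigr)^m-1\le\e^{\eps^2/32}-1\le\frac{\eps^2}{16}.
\]
By Chebyshev's inequality, $P$ has relative error at most $\eps/2$ with probability at least $3/4$. In that case $|\Q|/P$ approximates $Z_\Phi$ with relative error at most $\eps$. We return this number, or $0$ if $P=0$. The expected number of choices is at most $5mN$, and Section~\ref{sec:implementation} gives the time bound.
\end{proof}

\section{Near-Linear Time Exact Sampling}\label{sec:sample}

\subsection{An Absorbing Walk}
The following procedure maintains a history $h$ from $u_0$ and an assignment $x$ with $\pi_h(x)>0$. In the move at the end of a history $g$, we identify the copies in \eqref{eq:sides} with $g$ and its one-step extensions.

\begin{algo}[$\mathsf{Update}(\C,c;x)$]
Start with the empty history $h$, and repeat the applicable step.
\begin{enumerate}
\item If $h=h_0$, run $\Prop$. If it returns a negative history, replace $h$ by that history. Otherwise return $x$.
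\item If $h$ is any other positive complete history, return $x$.
\item In all other cases, let $g=h$ if $h$ is positive, and let $g$ be $h$ without its last choice if $h$ is negative. Follow the coupling of the move at the end of $g$ from the point $(h,x)$, and replace $(h,x)$ by the result.
\end{enumerate}
\end{algo}

\begin{lemma}[Correctness and efficiency of the update]\label{lem:update}
Suppose the strategy has a $\beta$-potential and $x\sim\mu_{\C-c}$. Then $\mathsf{Update}$ returns a sample from $\mu_\C$. In expectation it makes at most six iterations and at most one call to $\Prop$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sample}, assuming Lemma~\ref{lem:update}]
Draw $x\sim\nu$. For $i=1,\dots,m$, apply $\mathsf{Update}$ to $\C_i$ and its last constraint. By induction, the assignment after the $i$th call has law $\mu_{\C_i}$. By Lemmas~\ref{lem:propose} and~\ref{lem:update}, each call processes $O(1)$ moves in expectation. Section~\ref{sec:implementation} gives the running time.
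\end{proof}

\subsection{Analysis of the Walk}

\begin{proof}[Proof of Lemma~\ref{lem:update}]
Let $K$ be the substochastic kernel describing one iteration on pairs $(h,x)$, and let $a$ be the initial distribution. Define
\[
f(h,x)=\frac{|w(h)|\,\pi_h(x)}{\nu(\C-c)}.
\]
We claim that
\begin{equation}\label{eq:balance}
f=a+fK .
\end{equation}

Fix an incomplete history $g$. Up to the common factor $|w(g)|/\nu(\C-c)$, the restriction of $f$ to $g$ and its one-step extensions consists of the two measures in \eqref{eq:sides}.

If $g$ is positive, the histories that use its coupling in step (3) are $g$ and its negative extensions. These form the left side of \eqref{eq:sides}. Following the coupling therefore delivers exactly $f$ to the positive extensions of $g$.

If $g$ is negative, the histories that use its coupling are its negative extensions. These have positive coefficients and form the right side of \eqref{eq:sides}. Following the coupling delivers exactly $f$ to $g$ itself and to its positive extensions.

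Thus every nonempty positive history receives $f$ from the move preceding it, and every incomplete negative history receives $f$ from its own move. A complete negative history $h$ receives $f(h_0,x)|w(h)|=f(h,x)$ from step (1), by Lemma~\ref{lem:propose}. The empty history receives nothing, and there $f=a$. These are all the transitions, so \eqref{eq:balance} holds.

Iterating \eqref{eq:balance} gives $\sum_{t\ge0}aK^t\le f$. In other words, $f$ bounds the expected number of visits to each pair. The empty history and $h_0$ each have $f$-mass at most $1$. By Lemma~\ref{lem:convergence}(1), any other history $h$ has $f$-mass at most $|w(h)|H(h)$. The expected number of iterations is therefore at most $2+\sum_tM_t\le6$, and the expected number of visits to $h_0$ is at most one. In particular, the walk stops almost surely.

Finally, the walk stops at $h_0$ with probability $1-\sum|w(h)|$, where the sum is over negative complete histories. It always stops at the other positive complete histories. By the bound on visits and \eqref{eq:ratio}, the probability of returning $x$ is at most
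\[
\frac{\pi_{u_*}(x)}{\nu(\C-c)}\sum_{h\text{ complete}}w(h)=\frac{\pi_{u_*}(x)}{\nu(\C)}=\mu_\C(x).
\]
The output law and $\mu_\C$ both have mass one, so they are equal.
\end{proof}

\section{Beyond Independent Variables}

\subsection{Permutations}
Lemmas~\ref{lem:convergence}, \ref{lem:propose} and~\ref{lem:update} use only Definitions~\ref{def:move} and~\ref{def:potential} and the move $\Ins$. They do not need a product measure. To treat permutations, it suffices to find a substitute for $\Rel$ and a new potential.

\begin{proof}[Proof of Theorem~\ref{thm:perm}]
Let $\nu$ be uniform on permutations, with the rows as variables. A partial assignment is a set of cells in distinct rows and columns. The constraints are the edges of the given graph whose two cells lie in distinct rows and columns. Put $\eta=1/128$ and $\beta=n^{-2}$. We may assume $n\ge128$, since otherwise there are no constraints. A cell lies in at most $\eta n$ constraints, a row is involved in at most $\eta n^2$, and $m\le\eta n^3/2$. Define
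\[
\ln H(A,\sigma)=4\beta|\C\setminus A|+\frac{|\sigma|}{10}+\sum_{b\in T(A,\sigma)}\Bigl(5\beta+\frac4n\,\mathbf 1[b\cap\sigma\ne\varnothing]\Bigr).
\]
Adding a cell to $\sigma$ raises $\ln H$ by at most $0.1+9\eta<0.171$. We describe the strategy and bound $R=\sum_i|w_i|H(u_i)/H(u)$, omitting children with coefficient zero.

\emph{Case 1: $\sigma=\varnothing$.} Use $\Ins$. By \eqref{eq:insert}, $R\le\e^{-4\beta}+1.5/(n(n-1))\le\e^{-\beta}$.

\emph{Case 2: $|\sigma|>n/2$.} Restart. There is one child for each permutation $x$ with $\pi_u(x)>0$. Its state is $(\varnothing,\varnothing)$ and its coefficient is $\pi_u(x)$. The coupling sends $x$ to a fresh uniform permutation in this child, and restores $x$ in the backward direction. Here $R\le\e^{4\beta m-n/20}\le\e^{n/64-n/20}\le\e^{-\beta}$.

\emph{Case 3: $0<|\sigma|\le n/2$ and $T(u)\neq\varnothing$.} Let $b$ be the first member of $T(u)$. If $b\subseteq\sigma$, then $\pi_u=0$ and we use a move with no children. Otherwise use $\Drop(b)$. If $b\cap\sigma=\varnothing$, then $b$ is already satisfied and $R=\e^{-\beta}$. If $|b\cap\sigma|=1$, then $p_b^\sigma\le2/n$, and $R\le\e^{-\beta-4/n}(1+3/n)\le\e^{-\beta}$.

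\emph{Case 4: $0<|\sigma|\le n/2$ and $T(u)=\varnothing$.} Let $(v,j)$ be the first cell of $\sigma$, and let $\sigma'$ be $\sigma$ without this cell. There are $N=n-|\sigma|+1$ rows $y$ unassigned in $\sigma'$. For each, put $\sigma_y=\sigma'\cup\{(y,j)\}$. List the active constraints involving row $y$ as $b_1,\dots,b_r$, and put $A_i=A\setminus\{b_1,\dots,b_i\}$. Classifying a permutation by the last $b_i$ that it violates gives
\begin{equation}\label{eq:swap}
\pi_{A_r,\xi}=\pi_{A,\xi}+\sum_{i=1}^rp_{b_i}^{\xi}\,\pi_{A_i,\xi\cup b_i}
\qquad\text{for }\xi\in\{\sigma,\sigma_y\}.
\end{equation}
No constraint of $A_r$ involves row $v$ or row $y$. Exchanging the values in these rows therefore carries $\pi_{A_r,\sigma}$ to $\pi_{A_r,\sigma_y}$. Moreover, $N^{-1}\sum_y\pi_{A,\sigma_y}=\pi_{A,\sigma'}$. Averaging these couplings over $y$ gives a move with the following children:
\begin{itemize}
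\item $(A,\sigma')$, with coefficient $1$;
\item $(A_i,\sigma\cup b_i)$, with coefficient $-p_{b_i}^\sigma/N$, for each $y$ and $i$;
\item $(A_i,\sigma_y\cup b_i)$, with coefficient $p_{b_i}^{\sigma_y}/N$, for each $y$ and $i$.
\end{itemize}
To follow the coupling, first determine $y$. It is chosen uniformly in the copy of $u$, it is the row with value $j$ in the copy of $(A,\sigma')$, and it is part of the label of every other copy. Then exchange the values in rows $v$ and $y$, and classify the result by \eqref{eq:swap}.

The first child has potential $\e^{-0.1}H(u)$. Each other child deactivates at most $\eta n^2$ constraints and adds at most two cells. Its potential is at most $\e^{4\eta+0.342}H(u)\le1.5H(u)$. The absolute coefficients of these children sum to at most
\[
\frac{\eta n^2}{(n/2)(n/2-1)}+\frac{\eta n}{n/2}\le6.1\eta ,
\]
since $p_{b_i}^{\sigma_y}=0$ unless $b_i$ contains $(y,j)$. Hence $R\le\e^{-0.1}+9.15\eta<0.98<\e^{-\beta}$.

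So $H$ is a $\beta$-potential. Every move can be processed in polynomial time. In Case 2, $\Prop$ need not list the children: it draws a uniform extension of $\sigma$, tests $A$, and continues with probability $H(\varnothing,\varnothing)/H(u)$. The algorithms of Sections~\ref{sec:rand} and~\ref{sec:sample} now apply, with $n!$ in place of $|\Q|$.
\end{proof}

\subsection{Quantum Constraints}
The relative rank of a projector is its rank divided by the dimension of the space on which it acts. The obstruction is that non-commuting projectors can spread one rare state along a long path. It then interacts with many other rare states, although every qudit has small degree.

For a graph $G$, let $Z_G(\lambda)=\sum_I\lambda^{|I|}$, summed over independent sets. Sly and Sun~\cite{SS14} proved that, for fixed $r\ge3$ and $\lambda>(r-1)^{r-1}/(r-2)^r$, there is no FPRAS for $Z_G(\lambda)$ on $r$-regular graphs unless $\NP=\RP$.

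\begin{proof}[Proof of Theorem~\ref{thm:quantum}]
Let $\lambda=1/(q-1)$, and choose $r$ so large that this hardness result applies. Given an $r$-regular graph $G$ on $N$ vertices, replace each vertex by a path of $r$ qudits, one for each incident edge. Give each qudit the basis $|0\rangle,\dots,|q-1\rangle$, and call $0$ a \emph{hole}.

On two consecutive qudits of a path, place the projector onto
\[
\operatorname{span}\bigl(\{|00\rangle\}\cup\{|0a\rangle-|a0\rangle:1\le a<q\}\bigr),
\]
which has rank $q$. On the two qudits belonging to an edge of $G$, place $|00\rangle\langle00|$. All relative ranks are at most $1/q$, and each qudit lies in at most three projectors.

A vector is in the common kernel exactly when its coefficients have two properties. They are invariant under exchanging a hole with a neighboring non-hole on the same path. They also vanish on every string with holes at both qudits of some projector. The dimension of the kernel is therefore the number of equivalence classes of strings, under these exchanges, that contain no such string.

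A class is specified by the word obtained on each path after deleting its holes. Holes can be moved freely within a path. So a class is counted exactly when every path has at most one hole and the paths with a hole form an independent set $I$ of $G$. There are $(q-1)^{rN-|I|}$ classes for each $I$. The dimension equals $(q-1)^{rN}Z_G(\lambda)$, and the theorem follows.
\end{proof}

\section{Conclusions and Open Problems}

The quadratic gap between counting and existence in the classical local lemma requires variables of large degree. For bounded variable degree the gap is at most logarithmic. For $k$-SAT the counting threshold is $\Theta(2^{k/2})$, and for permutations with pairwise conflicts, counting is tractable within a constant factor of the existence threshold. In each case, verifying the single inequality \eqref{eq:drift} yields both an FPRAS and an exact sampler.

Three questions remain open.
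\begin{itemize}
\item Does $p(D+\Delta^2)\lesssim1$ suffice for general CSPs? The first term is needed for existence and the second because of the hard-core model. For bounded $\Delta$, this asks whether the logarithm in Condition~\ref{cond:general} can be removed.
\item What is the optimal constant in Condition~\ref{cond:sat}? Our potential bounds absolute values, so it discards the cancellations that make the hard-core model tractable up to its uniqueness threshold.
\item Can the factor $q^k$ be removed from the running time of the exact sampler when general constraints are available only through an evaluation oracle?
\end{itemize}

\end{document}
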